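# The generalized degrees of freedom of Gaussian networks with finite-precision channel knowledge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study single-hop Gaussian networks in which the receivers know the fading and the transmitters know only its statistics. The numbers of users and antennas, the link strengths and the multicast demands are arbitrary. We determine the capacity region to within $O(\log\log \mathrm{SNR})$ bits, in terms of the cone of entropy vectors, and show that this order of error cannot be improved. For the three- and four-user interference channels and the three-user broadcast channel, the description reduces to an explicit finite linear program. This determines their generalized degrees of freedom (GDoF) regions for all link strengths.

## 1. Introduction

### Previous results

The capacity of the two-user Gaussian interference channel is known to within one bit (Etkin, Tse and Wang [1]). Raja, Prabhakaran and Viswanath [2] extended this to compound channels. Sebastian, Karakus and Diggavi [3] obtained a constant gap for a class of fast fading laws.

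For larger networks, a standard robust model is *finite-precision channel state information at the transmitters* (CSIT). Davoodi and Jafar introduced the aligned-images method for this model and used it to prove the Lapidoth–Shamai–Wigger conjecture [4]. They described GDoF characterizations of broad classes of networks as a "distant but exciting possibility" [5]. To my knowledge, the best results for three or more users are the following.

* **Interference channel.** The GDoF are known for symmetric strengths [6], and in weak-interference regimes where treating interference as noise is optimal [7, 8]. They are also known for certain partially connected networks [9]. The general three-user case was open.
* **Broadcast channel.** With three single-antenna receivers, the region is known when $\max(\alpha_{im},\alpha_{ki})\le\alpha_{ii}$ and $\alpha_{ki}+\alpha_{im}\le\alpha_{ii}+\alpha_{km}$ for all $i,k,m$ [10]. Outside that regime, [10] singles out the cyclic $(1,2,2)$ channel as a challenging example and bounds its sum GDoF by $15/4$.
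* **Multi-antenna interference channel without CSIT.** The degrees of freedom region is known for two users [11], and for special antenna configurations with more users [12].

### New results

1. Theorem 1 gives the GDoF region of every network in the model of Section 2, and its capacity region to within $O(\log\log P)$.
2. Theorem 2 makes this a finite linear program for every network with three receivers and for the four-user interference channel. It also covers $K$-user interference channels in which each transmitter interferes with at most three receivers. Antenna numbers and strengths are arbitrary.
3. The sum GDoF of the cyclic $(1,2,2)$ broadcast channel is exactly $10/3$ (Theorem 3).
4. The $\log\log P$ term can really occur in the capacity (Theorem 4).

For general networks, Theorem 1 involves the entropy cone, and I do not claim a finite algorithm. Perfect CSIT is not considered.

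### Method

The key idea comes from [2]. Each transmitter superposes several layers, and each receiver decodes the interference only to a certain depth. The converse attaches one genie to each error event, revealing the layers that the event leaves correct. The two bounds then match inequality by inequality, so the split rates never have to be eliminated.

The argument in [2] needs each receiver to hear a single interferer. Lemma 3 removes this restriction. It shows that *every* code has, at each receiver, a time-varying effective noise floor. Entropically, the receiver resolves all the inputs above that floor and sees only noise below it. These floors define the layers, and the chain of layers in [2] becomes a distributive lattice.

Lemma 3 combines the collision estimate of [4] with a multiscale decomposition of the kind used for fractal projections by Falconer and Howroyd (see [13]). The encoder uses Marton's covering argument [14]. Indexing layers by sets of receivers, and the special role of three receivers, also appear in work on combination networks [15].

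## 2. Model and results

Logarithms are base 2. An empty maximum is 0.

### The channel

Receiver $k\in[K]$ has $N_k$ antennas. There are $M$ transmit antennas in total, and antenna $i$ belongs to transmitter $j(i)$. Antenna $r$ of receiver $k$ observes

$$Y_{kr}(t)=\sum_{i=1}^M P^{\alpha_{ki}/2}\,G_{kri}(t)\,X_i(t)+Z_{kr}(t).$$

Here $P\ge4$ and $\alpha_{ki}\in[0,A]$. The noise is i.i.d. $\mathcal{CN}(0,1)$, and $\frac1n\sum_t\mathbb E|X_i(t)|^2\le1$.

Transmitter $j$ has its own nonempty set $\mathcal M_j$ of independent messages. Message $m$ is wanted by a nonempty set $D(m)$ of receivers. The fading $G$ is independent of the messages and the noise. The receivers know $G$, and the transmitters know only its law. For constants $f\ge1$ and $\Delta$, we assume:

* **(F1) Finite precision.** In any block, any $s$ coefficients on links with $\alpha_{ki}>0$ have joint density at most $f^s$, conditionally on all other coefficients of the block.
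* **(F2) Bounded energy.** On each link, $\mathbb E|G(t)|^2\le\Delta$ and $\Pr[\frac1n\sum_{t\le n}|G(t)|^2>\Delta]\to0$.

These assumptions cover i.i.d. Rayleigh and Rician fading and the bounded-density model of [4, 10]. An absent link is modelled by $\alpha=0$ and $G=0$.

Let $\mathcal C(P)$ be the capacity region under average error probability. The GDoF region is the set of limits of $R(P)/\log P$ with $R(P)\in\mathcal C(P)$ and $P\to\infty$.

Receiver $k$ *hears* transmitter $j$ if $\alpha_{ki}>0$ for some antenna $i$ of $j$. We assume that every destination of a message hears its transmitter. Otherwise that message has bounded rate.

### Labels and floors

Relative to transmitter $j$, a receiver is

* *full* if it wants every message of $j$;
* *partial* if it hears $j$ but is not full;
* *deaf* otherwise.

Let $\mathcal K_j$ be the set of partial receivers. A *label* is a subset $S\subseteq\mathcal K_j$. Message $m\in\mathcal M_j$ has label $S(m)=D(m)\cap\mathcal K_j$.

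An *up-set* is a family of labels closed under taking supersets in $\mathcal K_j$. The up-sets form a lattice $\mathcal L_j$ under union and intersection. Write ${\uparrow}S$ for the family of supersets of $S$. Define $T_{jk}\in\mathcal L_j$ to consist of all labels if $k$ is full, the labels containing $k$ if $k$ is partial, and no labels if $k$ is deaf.

Let $\Gamma_j$ be the closed convex cone generated by the functions

$$F\mapsto H(U_F),\qquad U_F=(U_S)_{S\in F},\quad F\in\mathcal L_j,$$

where $(U_S)_{S\subseteq\mathcal K_j}$ ranges over families of finite-valued random variables.

A *floor* is a vector $\lambda\in[0,A]^K$. For an antenna $i$ of transmitter $j$, put

$$\chi_{ki}=(\alpha_{ki}-\lambda_k)^+,\qquad \tau_i(\lambda,S)=\max_{p\in\mathcal K_j\setminus S}\chi_{pi},\qquad \beta_{ki}(\lambda,F)=\max_{S\in T_{jk}\setminus F}\big(\chi_{ki}-\tau_i(\lambda,S)\big)^+ .$$

The layer with label $S$ will be sent with power $P^{-\tau_i(\lambda,S)}$. It then arrives below the level $P^{\lambda_p}$ at every partial receiver $p\notin S$.

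An *error pattern* at receiver $k$ is a tuple $\mathbf F=(F_j)_j$ of up-sets $F_j\subseteq T_{jk}$. It lists the layers decoded correctly. It is *trivial* if $F_j=T_{jk}$ for all $j$. Let

$$c_k(\lambda,\mathbf F)=\text{the sum of the }\min(N_k,M)\text{ largest of the numbers }\beta_{ki}(\lambda,F_{j(i)}),\quad i\in[M].$$

Only finitely many floors are needed. Set $\lambda_0=0$ and $\alpha_{0i}=0$, and consider the hyperplanes

$$\lambda_k=0,\qquad\lambda_k=A,\qquad \lambda_p-\lambda_q=(\alpha_{pi}-\alpha_{ki})-(\alpha_{qi'}-\alpha_{ki'}),\tag{1}$$

for $k\in[K]$, distinct $p,q\in\{0,\dots,K\}$, and $i,i'\in[M]$. Let $\mathcal V$ be the set of vertices of this arrangement in $[0,A]^K$. Its size is bounded in terms of $K$ and $M$.

### The main theorems

Call $(d,\rho,\nu)$ *feasible* if $d\ge0$, each $\rho_j\in\Gamma_j$, $\nu$ is a probability distribution on $\mathcal V$, and

$$\sum_{m\in\mathcal M_j:\,S(m)\in F}d_m\le\rho_j(F)\qquad\text{for all }j\text{ and }F\in\mathcal L_j,\tag{R}$$

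$$\sum_j\big[\rho_j(T_{jk})-\rho_j(F_j)\big]\le\mathbb E_{\lambda\sim\nu}\,c_k(\lambda,\mathbf F)\qquad\text{for all }k\text{ and }\mathbf F.\tag{E}$$

Let $\mathcal D$ be the closure of the set of vectors $d$ that occur in feasible triples. It is bounded, since $d_m\le\rho_j(T_{jk})\le MA$ for $k\in D(m)$.

**Theorem 1.** *For every network, the Hausdorff distance between $\mathcal C(P)$ and $(\log P)\mathcal D$ is $O(\log\log P)$ as $P\to\infty$. In particular, $\mathcal D$ is the GDoF region.*

Let $e_S(F)=\mathbf 1\{S\in F\}$. When $|\mathcal K_j|=3$, also let

$$e_\oplus(F)=\min\big(2,\ \#\{k:\{k\}\in F\}\big).$$

This is the entropy function obtained by placing two independent bits and their sum on the three singleton labels. Let $\Gamma_j^0\subseteq\Gamma_j$ be the cone generated by the $e_S$, together with $e_\oplus$ when it is defined.

**Theorem 2.** *Suppose $|\mathcal K_j|\le3$ for all $j$. Then replacing each $\Gamma_j$ by $\Gamma_j^0$ does not change $\mathcal D$. Hence $\mathcal D$ is a polytope, given by the finite linear system (R), (E). The distance in Theorem 1 is at most $C\log\log P$ for all $P\ge4$, with $C$ independent of $\alpha\in[0,A]^{K\times M}$. If $K\le3$, the generator $e_\oplus$ can be omitted.*

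The two basic cases read as follows.

**Three-user single-antenna interference channel.** Adjoin $j$ to each label of transmitter $j$. Then $d$ is in the GDoF region if and only if there are a distribution $\nu$ on $\mathcal V$ and numbers $r_{j,S}\ge0$, for $j\in S\subseteq[3]$, with $d_j\le\sum_Sr_{j,S}$ and

$$\sum_{(j,S)\in\mathcal E}r_{j,S}\le\mathbb E_\nu\max_{(j,S)\in\mathcal E}\Big(\chi_{kj}-\max_{p\notin S}\chi_{pj}\Big)^+$$

for every $k$ and every set $\mathcal E$ of pairs $(j,S)$ with $j,k\in S$.

**Broadcast channel with three single-antenna receivers and private messages.** Here $d$ is in the GDoF region if and only if there are $\nu$ and numbers $r_S\ge0$ with

$$\sum_{k\in B}d_k\le\sum_{S\cap B\ne\emptyset}r_S,\qquad \sum_{S\in\mathcal E}r_S\le\mathbb E_\nu\max_{S\in\mathcal E}\max_i\Big(\chi_{ki}-\max_{p\notin S}\chi_{pi}\Big)^+\tag{2}$$

for all $B\subseteq[3]$, all $k$, and all families $\mathcal E$ of sets containing $k$.

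Allowing arbitrary $\mathcal E$ adds nothing to (E). Indeed, closing $\mathcal E$ downward within $T_{jk}$ leaves the right side unchanged, because $\tau_i(\lambda,S)$ is nonincreasing in $S$.

*Real signals.* Theorems 1–3 also hold for real channels, with $\frac12\log P$ in place of $\log P$. In the proofs, digits then have one bit instead of two, and $\kappa/\zeta_t^2$ in Lemma 2 becomes $\sqrt{2\pi}f/\zeta_t$.

## 3. Two preliminary lemmas

In Sections 3–5, implied constants depend only on $f,\Delta,A$ and the numbers of antennas and messages.

**Lemma 1.** *For each finitely supported distribution on $[0,A]^K$, some distribution on $\mathcal V$ gives the same right sides in (E). If $A$ and all $\alpha_{ki}$ are integers, then $\mathcal V\subseteq\{0,\dots,A\}^K$.*

*Proof.* Each $\beta_{ki}$ is built by maxima and minima from the affine forms $(\alpha_{ki}-\lambda_k)-(\alpha_{pi}-\lambda_p)$, $0\le p\le K$. The choice $p=k$ gives the zero form. For fixed $k$, the order of these forms over all $(i,p)$ is constant on each cell of (1). So every $c_k(\cdot,\mathbf F)$ is affine on each closed cell. Write each floor as a convex combination of the vertices of its cell.

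A vertex solves $K$ independent equations of the form $\lambda_p-\lambda_q=\text{constant}$. These form a spanning tree on $\{0,\dots,K\}$, which gives integrality. ∎

From now on, $\nu$ may therefore be any finitely supported distribution of floors.

**Lemma 2.** *Fix $k$ and complex numbers $z_{it}$. Let $\zeta_t=\max\{|z_{it}|:\alpha_{ki}>0\}$ and $\kappa=2\pi f$. Then*

$$\mathbb E\exp\Big(-\frac12\sum_{t,r}\Big|\sum_iG_{kri}(t)z_{it}\Big|^2\Big)\le\prod_t\min(1,\kappa/\zeta_t^2)^{N_k}.$$

*Proof.* Bound by 1 the factors at times with $\zeta_t^2\le\kappa$. At each other time, choose an antenna $i(t)$ attaining $\zeta_t$. Condition on all coefficients except the $G_{k,r,i(t)}(t)$, and apply (F1). The integral factorizes, and each factor is $f\int_{\mathbb C}e^{-|gz+w|^2/2}dg=\kappa/|z|^2$ with $|z|=\zeta_t$. ∎

## 4. The converse

Fix a code of length $n$. We may take the encoders to be deterministic. Put

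$$\ell=\tfrac12\log P,\qquad a_{ki}=\lfloor\ell\alpha_{ki}\rfloor,\qquad L=\lfloor\ell A\rfloor.$$

For $z\in\mathbb C$ and an integer $s\ge0$, the *cell of depth $s$* is

$$[z]_s=(\lfloor2^s\operatorname{Re}z\rfloor,\lfloor2^s\operatorname{Im}z\rfloor)\in\mathbb Z^2.$$

*Digit $s$* of $z$ is the two-bit symbol that refines $[z]_s$ to $[z]_{s+1}$. Two cells are *neighbours* if each coordinate differs by at most 1. Points in non-neighbouring cells of depth $s$ are at distance at least $2^{-s}$.

Let $X^0=([X_i(t)]_0)_{i,t}$. The power constraint gives $H(X^0)=O(n)$. For $u\in\{0,\dots,L\}^n$, write $|u|=\sum_tu_t$ and

$$Q_k(u,x)=\big([x_i(t)]_{(a_{ki}-u_t)^+}\big)_{i,t}.$$

This array lists, separately for each antenna, the part of the input that reaches receiver $k$ above amplitude $2^{u_t}$.

### Every code has a noise floor

**Lemma 3.** *Fix $k$. Let $W$ be a function of the messages that determines $X^0$. There is a function $\Lambda\in\{0,\dots,L\}^n$ of $(W,X)$ such that*

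$$h(Y_k\mid W,G)\ge H\big(Q_k(\Lambda,X)\mid W,\Lambda\big)+2N_k\,\mathbb E|\Lambda|-n\log(L+1)-O(n).$$

*Proof.* Write $N=N_k$. Fix a value of $W$, and let $\mu$ be the conditional law of $X$. Let $B_u(x)$ be the set of $x'$ for which $Q_k(u,x')$ and $Q_k(u,x)$ are neighbours in every entry. For $x$ in the support of $\mu$, choose

$$\Lambda(x)\in\arg\max_u\ 4^{-N|u|}\mu(B_u(x)).$$

Write the channel as $Y_k=\mathsf HX+Z$. For $x,x'$ in the support, let $u_t\ge0$ be the least integer for which all the time-$t$ entries of $Q_k(u,x)$ and $Q_k(u,x')$ are neighbours. The cells of depth 0 agree, so $u_t\le L$. By construction $x'\in B_u(x)$.

If $u_t\ge1$, some antenna $i$ has non-neighbouring cells at depth $(a_{ki}-u_t+1)^+$. That depth must be positive. Hence $\alpha_{ki}>0$ and $P^{\alpha_{ki}/2}|x_i(t)-x_i'(t)|\ge2^{u_t-1}$. By Lemma 2,

$$\mathbb E_G\,e^{-\|\mathsf H(x-x')\|^2/2}\le(4\kappa)^{nN}4^{-N|u|}.$$

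Let $p(\cdot\mid G)$ be the output density under $\mu$. Integrate out the noise, and then group the points $x'$ by their vector $u$:

$$\begin{aligned}\mathbb E_{G,Z}\,p(\mathsf Hx+Z\mid G)&=(2\pi)^{-nN}\sum_{x'}\mu(x')\,\mathbb E_G\,e^{-\|\mathsf H(x-x')\|^2/2}\\&\le(4f)^{nN}(L+1)^n\,4^{-N|\Lambda(x)|}\mu(B_{\Lambda(x)}(x)).\end{aligned}$$

Jensen's inequality, applied for each fixed $x$, gives

$$h(Y_k\mid G)\ge-\mathbb E\log\mu(B_\Lambda(X))+2N\,\mathbb E|\Lambda|-n\log(L+1)-O(n).$$

For each $u$ and each array of cells $q$, let

$$\psi_u(q)=9^{-nM}\mu\{x':Q_k(u,x')\text{ neighbours }q\text{ in every entry}\}.$$

Every array has $9^{nM}$ neighbours, so $\psi_u$ is a probability distribution. Cross-entropy is at least entropy, conditionally on each value of $\Lambda$. Therefore

$$-\mathbb E\log\mu(B_\Lambda(X))+nM\log9=-\mathbb E\log\psi_\Lambda(Q_k(\Lambda,X))\ge H(Q_k(\Lambda,X)\mid\Lambda).$$

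Now average over $W$. ∎

### One genie for each error pattern

**Proposition 4.** *If $R$ is achievable, there are $\rho_j\in\Gamma_j$ and $\nu$ such that $(R/\log P,\rho,\nu)$ satisfies (R) and (E) up to an additive error $O(\log\log P/\log P)$.*

*Proof.* Take a reliable sequence of codes. Write $\lesssim$ for inequality up to an additive $O(n\log\log P)+o(n)$.

Let $W_k$ be the tuple of messages wanted by receiver $k$. Apply Lemma 3 with $W=(W_k,X^0)$ to obtain $\Lambda_k$. Set $\Theta=(X^0,\Lambda_1,\dots,\Lambda_K)$. Then

$$H(\Theta)\le nK\log(L+1)+O(n)\lesssim0.$$

Given $\Theta$, assign to digit $s$ of $X_i(t)$, for $0\le s<L$, the label

$$\{p\in\mathcal K_{j(i)}:\ s<a_{pi}-\Lambda_p(t)\}.$$

Let $U_{j,S}$ be the list of all digits and messages of transmitter $j$ with label $S$. Define

$$\rho_j(F)=\frac{H(U_{j,F}\mid\Theta)}{n\log P}.$$

This is a nonnegative combination of entropy functions, so $\rho_j\in\Gamma_j$. Let $\nu$ be the law of $\lambda(t)=(\Lambda_k(t)/\ell)_k$, with $t$ uniform on $[n]$.

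The list $U_{j,F}$ contains every message of $j$ with label in $F$. Conditioning on $\Theta$ costs at most $H(\Theta)$, which proves (R) up to the stated error. To prove (E), fix $k$ and $\mathbf F$.

*Step 1: the transmitters remain almost independent.* Write $U_j=U_{j,T_{jk}}$ and $U=(U_j)_j$. Let $W^j$ be all the messages of transmitter $j$, and let $\mathbf W=(W^j)_j$. Given $\Theta$, the list $U_j$ is a function of $W^j$. Hence

$$\begin{aligned}\sum_jH(U_j\mid\Theta)&=\sum_j\big[H(W^j\mid\Theta)-H(W^j\mid U_j,\Theta)\big]\\&\le H(\mathbf W)-H(\mathbf W\mid U,\Theta)\ \le\ H(\Theta)+H(U\mid\Theta).\end{aligned}$$

*Step 2: a lower bound on the output entropy.* Given $\Theta$, the pair $(W_k,Q_k(\Lambda_k,X))$ determines $U$. Indeed, if $k$ is full for $j$, then $W_k$ contains $W^j$. If $k$ is partial, then $U_j$ consists of messages wanted by $k$ and digits with $s<a_{ki}-\Lambda_k(t)$. If $k$ is deaf, then $U_j$ is empty.

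Step 1, Lemma 3 and Fano's inequality give, in that order,

$$\begin{aligned}\sum_jH(U_j\mid\Theta)&\lesssim H(W_k)+H\big(Q_k(\Lambda_k,X)\mid W_k,X^0,\Lambda_k\big)\\&\lesssim H(W_k)+h(Y_k\mid W_k,G)-2N_k\mathbb E|\Lambda_k|\\&\lesssim h(Y_k\mid G)-2N_k\mathbb E|\Lambda_k|.\end{aligned}\tag{3}$$

*Step 3: the genie.* Let $b_{it}\ge0$ be the least integer such that every digit $s$ of $X_i(t)$ with $0\le s<a_{ki}-\Lambda_k(t)-b_{it}$ has its label in $F_{j(i)}$. It is a function of $\Theta$. We claim that

$$b_{it}\le\ell\,\beta_{ki}(\lambda(t),F_{j(i)})+1.\tag{4}$$

Suppose $b_{it}>0$, and write $j=j(i)$. By minimality, $s=a_{ki}-\Lambda_k(t)-b_{it}$ is nonnegative and digit $s$ has a label $S\notin F_j$. Since $s<a_{ki}-\Lambda_k(t)$, receiver $k$ hears $j$ and $S\in T_{jk}$. For each $p\in\mathcal K_j\setminus S$ we have $s\ge a_{pi}-\Lambda_p(t)$. Thus $s\ge\ell\tau_i(\lambda(t),S)-1$, which proves (4).

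Let $\theta_t$ be the $N_k$-th largest of the $b_{it}$, or 0 if $M<N_k$. The genie reveals $\Theta$, the lists $U_{j,F_j}$, and the digits with

$$a_{ki}-\Lambda_k(t)-b_{it}\le s<a_{ki}-\Lambda_k(t)-\theta_t.$$

This determines the cell of each $X_i(t)$ at depth $(a_{ki}-\Lambda_k(t)-\theta_t)^+$. Subtract from $Y_{kr}(t)$ the contribution of the corners of these cells. Given $\Theta$, the remainder has second moment $O(4^{\Lambda_k(t)+\theta_t})$, by (F2). The Gaussian maximum-entropy bound now gives

$$h(Y_k\mid G)\lesssim\sum_jH(U_{j,F_j}\mid\Theta)+2N_k\mathbb E|\Lambda_k|+2\,\mathbb E\sum_t\Big[N_k\theta_t+\sum_i(b_{it}-\theta_t)^+\Big].\tag{5}$$

The bracket equals the sum of the $\min(N_k,M)$ largest $b_{it}$. By (4), it is at most $\ell c_k(\lambda(t),\mathbf F)+N_k$.

Combine (3) and (5). The terms $2N_k\mathbb E|\Lambda_k|$ cancel. Dividing by $n\log P=2n\ell$ and taking $n$ large gives (E) up to the stated error. ∎

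## 5. Achievability

**Proposition 5.** *There is a constant $C$ with the following property. Suppose $(d,\rho,\nu)$ is feasible and (E) has slack at least $C\log\log P/\log P$ for every nontrivial pattern. Then the rates $R_m=(d_m\log P-3)^+$ are achievable.*

*If every $\rho_j\in\Gamma_j^0$, slack is needed only when the left side of (E) is positive.*

*Proof.* As usual, we ignore the rounding of $2^{nR_m}$.

*Step 1: layer indices.* Entropy functions are closed under addition, so their positive multiples are dense in $\Gamma_j$. Choose finite random variables $(U_{j,S})_S$ and $\gamma_j>0$ with

$$|\gamma_jH(U_{j,F})-\rho_j(F)\log P|\le1\quad\text{for all }F\in\mathcal L_j.$$

If $\rho_j\in\Gamma_j^0$, do this by approximating its coefficients while keeping the zero coefficients zero. Then, for $F\subseteq T$, the equality $\rho_j(F)=\rho_j(T)$ implies that $U_{j,F}$ determines $U_{j,T}$.

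Take $\lceil\gamma_jn\rceil$ independent copies of this family, with joint law $p$. Let $\Omega_j$ be the set of outcomes $u$ satisfying

$$\Big|-\tfrac1n\log p(u_F)-\rho_j(F)\log P\Big|\le2\quad\text{for all }F\in\mathcal L_j.$$

By the law of large numbers, $p(\Omega_j)\to1$. For up-sets $F\subseteq T$ and $u\in\Omega_j$, summing probabilities gives

$$\#\{u'_T:u'\in\Omega_j,\ u'_F=u_F\}\le2^{n[(\rho_j(T)-\rho_j(F))\log P+4]}.\tag{6}$$

*Step 2: embedding the messages.* For each $m\in\mathcal M_j$ with $R_m>0$, let $\phi_m$ be an independent, uniformly random map from the values of $u_{{\uparrow}S(m)}$ to $[2^{nR_m}]$. To send $w=(w_m)$, the transmitter picks $u\in\Omega_j$ with $\phi_m(u_{{\uparrow}S(m)})=w_m$ for all these $m$.

Let $\Sigma_w$ be the $p$-mass of the set of such $u$. For a nonempty set $B$ of positive-rate messages, put $F_B=\bigcup_{m\in B}{\uparrow}S(m)$. By (R),

$$R(B):=\sum_{m\in B}R_m\le\rho_j(F_B)\log P-3.$$

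Group the pairs $u,u'$ by the set $B$ of maps whose arguments coincide. This gives

$$\frac{\operatorname{Var}\Sigma_w}{(\mathbb E\Sigma_w)^2}\le\frac1{p(\Omega_j)}\sum_{B\ne\emptyset}2^{nR(B)}\max_{u\in\Omega_j}p(u_{F_B})\le\frac{2^{|\mathcal M_j|}\,2^{-n}}{p(\Omega_j)}\to0.$$

By Chebyshev's inequality, we can fix the maps, and a choice of $u$ for each $w$, so that encoding fails for a vanishing fraction of the tuples $w$. If $k\in D(m)$, then ${\uparrow}S(m)\subseteq T_{jk}$. So it suffices for receiver $k$ to recover $u_{j,T_{jk}}$ for every $j$.

*Step 3: superposition.* Fix floors $\lambda(1),\dots,\lambda(n)$ whose empirical distribution tends to $\nu$. For every $i,t,S$ and every value of $u_{j(i),{\uparrow}S}$, draw an independent symbol $\xi_{i,t,S}(u_{j(i),{\uparrow}S})$ uniformly from the unit disc. Send

$$X_i(t)=2^{-K}\sum_{S\subseteq\mathcal K_{j(i)}}P^{-\tau_i(\lambda(t),S)/2}\,\xi_{i,t,S}(u_{j(i),{\uparrow}S}).\tag{7}$$

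Then $|X_i(t)|\le1$.

*Step 4: decoding.* A *candidate* at receiver $k$ is a tuple $v=(v_j)$, where $v_j$ is the restriction to $T_{jk}$ of an element of $\Omega_j$. Let $X_i^v(t)$ be the corresponding sum (7), restricted to $S\in T_{j(i)k}$. The receiver accepts $v$ if

$$\sum_{t,r}P^{-\lambda_k(t)}\Big|Y_{kr}(t)-\sum_iP^{\alpha_{ki}/2}G_{kri}(t)X_i^v(t)\Big|^2\le C_0n.$$

Every omitted layer has $\alpha_{ki}-\tau_i(\lambda(t),S)\le\lambda_k(t)$. So for the true candidate $v$, each summand is at most $(\sum_i|G_{kri}(t)|+|Z_{kr}(t)|)^2$. By (F2), for a suitable constant $C_0$, the true candidate is accepted with probability tending to 1.

A candidate $v'\ne v$ defines the nontrivial error pattern

$$F_j=\{S\in T_{jk}:v'_j\text{ and }v_j\text{ agree on }{\uparrow}S\}.$$

Put $z_{it}=P^{(\alpha_{ki}-\lambda_k(t))/2}(X_i^{v'}(t)-X_i^v(t))$. If both candidates are accepted, the triangle inequality gives

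$$\sum_{t,r}\Big|\sum_iG_{kri}(t)z_{it}\Big|^2\le4C_0n.\tag{8}$$

The $z_{it}$ are independent of each other and of $G$. Suppose $\beta=\beta_{ki}(\lambda(t),F_{j(i)})>0$. Then $\alpha_{ki}>0$. The label attaining $\beta$ contributes to $z_{it}$ a term $2^{-K}P^{\beta/2}\xi$ that is independent of the other terms. So $z_{it}$ has density $O(P^{-\beta})$. Splitting the integral at $|z|^2=P^\beta$ gives

$$\mathbb E\min(1,\kappa/|z_{it}|^2)=O(P^{-\beta}\log P).$$

At each time, let $I(t)$ consist of the $\min(N_k,M)$ antennas with the largest $\beta$, omitting those with $\beta=0$. In the notation of Lemma 2,

$$\min(1,\kappa/\zeta_t^2)^{N_k}\le\prod_{i\in I(t)}\min(1,\kappa/|z_{it}|^2).$$

Markov's inequality and Lemma 2 therefore bound the probability of (8) by

$$e^{2C_0n}\,\big(O(\log P)\big)^{nN_k}\,P^{-\sum_tc_k(\lambda(t),\mathbf F)}.$$

By (6), at most $2^{O(n)}P^{n\sum_j[\rho_j(T_{jk})-\rho_j(F_j)]}$ candidates have pattern $\mathbf F$. With the assumed slack and $C$ large enough, the union bound tends to 0. Hence a good deterministic codebook exists.

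Finally, suppose all $\rho_j\in\Gamma_j^0$. By Step 1, a nontrivial pattern for which the left side of (E) vanishes has no candidates, so it needs no slack. ∎

## 6. Proof of Theorem 1

Let $\eta=C\log\log P/\log P$, with $C$ large enough for Propositions 4 and 5. Let $\alpha_*$ be the least positive $\alpha_{ki}$.

Let $\lambda^{(k)}$ be the floor with coordinate $k$ equal to 0 and all others equal to $A$. Let $\nu_0$ be uniform on these $K$ floors. At $\lambda^{(k)}$, every $S\in T_{jk}$ has $\tau_i=0$. If $F_j\ne T_{jk}$, then $k$ hears $j$. Consequently

$$\mathbb E_{\nu_0}c_k(\lambda,\mathbf F)\ge\alpha_*/K\quad\text{for every nontrivial }\mathbf F.$$

Put $\delta=K\eta/\alpha_*$, which is at most $1/2$ for large $P$. Given $\rho$ and $\nu$, set

$$\rho'=(1-\delta)\rho,\qquad\nu'=(1-\delta)\nu+\delta\nu_0.$$

Suppose $R$ is achievable, and take $(d,\rho,\nu)$ from Proposition 4, with $d=R/\log P$. Let $d'=(1-\delta)(d-\eta)^+$. Then $(d',\rho',\nu')$ satisfies (R) and (E) exactly. Since $\mathcal D$ is bounded, $\|d-d'\|=O(\eta)$.

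Conversely, if $(d,\rho,\nu)$ is feasible, then $((1-\delta)d,\rho',\nu')$ has slack at least $\eta$ for every nontrivial pattern. Proposition 5 gives achievable rates within $O(\log\log P)$ of $d\log P$. ∎

## 7. Proof of Theorem 2

Every $\rho\in\Gamma_j$ vanishes at $\emptyset$, is monotone, and is submodular:

$$\rho(F)+\rho(F')\ge\rho(F\cup F')+\rho(F\cap F').$$

**Lemma 6.** *Let $|\mathcal K_j|\le3$, and let $\rho$ have these three properties. There is $\rho^*\in\Gamma_j^0$ with $\rho^*\ge\rho$ on $\mathcal L_j$ and $\rho^*(T_{jk})=\rho(T_{jk})$ for all $k$.*

*Proof.* Write $\top$ for the family of all labels, and $T_p$ for the labels containing $p$. Let $\rho_p=\rho(T_p)$ and $\sigma=\rho(\bigcup_pT_p)$. We specify the coefficients $r_S$ of $e_S$ and $r_\oplus$ of $e_\oplus$.

If $|\mathcal K_j|\le1$, the lattice is a chain and $\rho\in\Gamma_j^0$. If $\mathcal K_j=\{1,2\}$, take

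$$r_\emptyset=\rho(\top)-\sigma,\quad r_1=\sigma-\rho_2,\quad r_2=\sigma-\rho_1,\quad r_{12}=\rho_1+\rho_2-\sigma.$$

Then $\rho^*=\rho$ except at $T_1\cap T_2$, where submodularity gives $\rho^*\ge\rho$.

Now let $\mathcal K_j=\{1,2,3\}$. Below, $\{p,q,s\}=\{1,2,3\}$, and juxtaposition means intersection. Put

$$\rho_{pq}=\rho(T_p\cup T_q),\qquad I_{pq}=\rho_p+\rho_q-\rho_{pq},\qquad I=\sum_p\rho_p-\sum_{p<q}\rho_{pq}+\sigma,$$

$$c=\rho(T_1T_2T_3),\qquad t=\max(c,I).$$

Take

$$r_\emptyset=\rho(\top)-\sigma,\quad r_p=\sigma-\rho_{qs},\quad r_{pq}=I_{pq}-t,\quad r_{123}=t,\quad r_\oplus=t-I.$$

These are nonnegative, because $I_{pq}\ge\rho(T_pT_q)\ge c$ and $I_{pq}-I=\rho_{ps}+\rho_{qs}-\rho_s-\sigma\ge0$.

The lattice has 20 elements. Substitution shows that $\rho^*=\rho$ on the nine elements $\emptyset$, $T_p$, $T_p\cup T_q$, $T_1\cup T_2\cup T_3$ and $\top$. Four more are covered by $\rho^*(T_pT_q)=I_{pq}$ and $\rho^*(T_1T_2T_3)=t\ge c$. The remaining seven are:

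| $F$ | $\rho^*(F)$ |
|---|---|
| $T_pT_q\cup T_pT_s=T_p\cap(T_q\cup T_s)$ | $I_{pq}+I_{ps}-t$ |
| $T_p\cup T_qT_s=(T_p\cup T_q)\cap(T_p\cup T_s)$ | $\rho_p+I_{qs}-t$ |
| $(T_1T_2\cup T_1T_3)\cup T_2T_3=(T_1\cup T_2T_3)\cap(T_2\cup T_3)$ | $I_{12}+I_{13}+I_{23}-2t$ |

In each union form, the two parts intersect in $T_1T_2T_3$. Submodularity, applied row by row, therefore bounds $\rho(F)$ by the right column with $c$ in place of $t$.

In each intersection form, the two parts have union $T_1\cup T_2\cup T_3$. Submodularity bounds $\rho(F)$ by, respectively,

$$\rho_p+\rho_{qs}-\sigma,\qquad\rho_{pq}+\rho_{ps}-\sigma,\qquad\rho_{12}+\rho_{13}+\rho_{23}-2\sigma.$$

These equal the right column with $I$ in place of $t$. Since $t\in\{c,I\}$, we get $\rho(F)\le\rho^*(F)$. ∎

Replacing $\rho_j$ by $\rho_j^*$ can only increase the right side of (R) and decrease the left side of (E). So $\Gamma_j^0$ gives the same region. That region is a bounded projection of a polyhedron, hence a polytope.

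*The uniform gap.* Let $\eta$ be as in Section 6. For $\rho_j\in\Gamma_j^0$, replace each coefficient $r$ by $(r-\eta)^+$, and replace $d$ by $(d-11\eta)^+$. Each $\rho_j(F)$ falls by at most $10\eta$. The left side of (E) is a combination of the coefficients with nonnegative integer weights. It therefore either becomes 0 or falls by at least $\eta$.

Applied after Proposition 4 and Lemma 6, this operation produces a feasible triple. Applied to a feasible triple, it produces one satisfying the last clause of Proposition 5. No constant depends on $\alpha$.

*Three receivers.* If $K=3$ and $|\mathcal K_j|=3$, no receiver is full for $j$. The function $e_{\{1\}}+e_{\{2\}}+e_{\{3\}}$ dominates $e_\oplus$ and agrees with it on every up-set contained in some $T_{jk}$. So it can replace $e_\oplus$. ∎

## 8. The cyclic (1,2,2) broadcast channel

This channel has three transmit antennas and three single-antenna receivers, with $\alpha_{kk}=1$ and $\alpha_{ki}=2$ for $i\ne k$.

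**Theorem 3.** *Its sum GDoF is $10/3$.*

*Proof.* For an ordering $(p,q,k)$ of the receivers, add three inequalities from (2). At receiver $p$, take all sets containing $p$. At $q$, take those containing $q$ but not $p$. At $k$, take $\{k\}$. This gives

$$d_1+d_2+d_3\le\mathbb E_\nu\Big[\max_i\chi_{pi}+\max_i(\chi_{qi}-\chi_{pi})^++\max_i\big(\chi_{ki}-\max(\chi_{pi},\chi_{qi})\big)^+\Big].\tag{9}$$

Average over the six orderings. By Lemma 1 and symmetry, only the following floors need to be checked.

| $\lambda$ | 000 | 001 | 002 | 011 | 012 | 022 | 111 | 112 | 122 | 222 |
|---|---|---|---|---|---|---|---|---|---|---|
| first term | 2 | 5/3 | 4/3 | 4/3 | 1 | 2/3 | 1 | 2/3 | 1/3 | 0 |
| second term | 1 | 1 | 1 | 1 | 5/6 | 2/3 | 1 | 2/3 | 1/3 | 0 |
| third term | 0 | 2/3 | 2/3 | 1/3 | 2/3 | 2/3 | 0 | 2/3 | 1/3 | 0 |
| total | 3 | **10/3** | 3 | 8/3 | 5/2 | 2 | 2 | 2 | 1 | 0 |

So the sum GDoF is at most $10/3$.

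Now let $\nu$ be uniform on the permutations of $(0,0,1)$. At receiver 1, the decoding constraints in (2) reduce to

$$r_1\le\tfrac23,\quad r_1+r_{12}\le1,\quad r_1+r_{13}\le1,\quad r_1+r_{12}+r_{13}\le\tfrac43,\quad r_1+r_{12}+r_{13}+r_{123}\le\tfrac53.$$

The other receivers are symmetric. The values $r_k=\frac23$ and $r_{pq}=r_{123}=\frac13$ satisfy all these constraints and support $d_1=d_2=d_3=\frac{10}9$. ∎

Coding jointly across different floors is necessary here. For a single floor with $\lambda_1\le\lambda_2\le\lambda_3$, the ordering $(1,2,3)$ in (9) gives at most $2+1+0=3$. So time-sharing between single-floor schemes cannot exceed 3.

## 9. The $\log\log P$ term is necessary

Take one transmitter with two antennas, two single-antenna receivers with private messages, and i.i.d. Rayleigh fading:

$$Y_1=\sqrt P\,G_{11}X_1+G_{12}X_2+Z_1,\qquad Y_2=\sqrt P\,(G_{21}X_1+G_{22}X_2)+Z_2.$$

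With $A=1$, (E) gives $r_2+r_{12}\le\mathbb E_\nu(1-\lambda_2)$ and $r_1\le\mathbb E_\nu\lambda_2$. So the sum GDoF is 1.

**Theorem 4.** *The sum capacity of this channel is $\log P+\Theta(\log\log P)$.*

*Proof.* The upper bound is Theorem 1. The lower bound adapts the digit construction of Kakeya-type sets due to Sawyer [16].

Let $b$ be the largest integer with $2b\,4^b\le\log P$. Then $2b=(1-o(1))\log\log P$. Let $q_0,\dots,q_{4^b-1}$ list the points of the grid $2^{-b}\mathbb Z^2$ in the square $[0,1)^2\subset\mathbb C$. Put $q_s=0$ for $s\ge4^b$.

Let $V$ be uniform on the square, and expand $V=\sum_{s\ge0}2^{-bs}V_s$ with each $V_s$ among these grid points. Let $U\sim\mathcal{CN}(0,1)$ be independent of $V$. Define

$$\varphi(V)=-\sum_sq_s2^{-bs}V_s,\qquad X_1=V/5,\qquad X_2=(\varphi(V)+U)/5.$$

Since $|\varphi|\le4$, the power constraints hold. Independent random codebooks for $V$ and $U$ achieve $R_1=I(V;Y_1\mid G)$ and $R_2=I(U;Y_2\mid G)$.

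Given $G$, the estimate $5Y_1/(\sqrt PG_{11})$ of $V$ has mean square error at most $25(1+|G_{12}|^2)/(P|G_{11}|^2)$. Hence $R_1\ge\log P-O(1)$. Also,

$$h(Y_2\mid G)\ge h(Y_2\mid V,G)\ge\log P-O(1).$$

It remains to bound $h(Y_2\mid U,G)$. For every fixed $G$, this entropy is at most $\log P+\log(1+\|G\|^2)+O(1)$.

Suppose that $q=G_{21}/G_{22}$ lies in the square. This has a fixed probability $p_0>0$. Choose $s_0<4^b$ with $|q-q_{s_0}|\le\sqrt2\,2^{-b}$. In the expansion

$$qV+\varphi(V)=\sum_s(q-q_s)2^{-bs}V_s,$$

the terms with $s<s_0$ are determined by $2bs_0$ bits. The remaining terms sum to $O(2^{-b(s_0+1)})$. Since $P4^{-b(s_0+1)}\ge1$, the entropy for this $G$ is at most

$$2bs_0+\log\big(P4^{-b(s_0+1)}\big)+\log(1+\|G\|^2)+O(1)=\log P-2b+\log(1+\|G\|^2)+O(1).$$

Averaging over $G$ gives $R_2\ge2bp_0-O(1)=\Omega(\log\log P)$. ∎

Thus the error term in Theorems 1 and 2 cannot be replaced by $o(\log\log P)$.
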